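# Epipelagic Langlands parameters and rigidity of Kloosterman sheaves in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reeder and Yu predicted that the Langlands parameter attached to a stable functional has no inertia invariants on the adjoint representation and has adjoint Swan conductor $|\Phi|/m$. Yun attached to each stable functional a local system on $\mathbb G_m$ and conjectured that it is rigid. We prove both statements for Yun's local systems, for all split simply connected almost simple groups, all stable functionals and all primes $p$. This yields parameters with the predicted properties over every nonarchimedean local field, including $\mathbb Q_2$. We also extend Romano's description of stable vectors from $F_4$ to all types and prove her conjecture on dual cyclic vectors.

## 1. Introduction

Let $G$ be a split, simply connected, almost simple group over $\mathbb Z$, with roots $\Phi$, Weyl group $W$ and Coxeter number $h$. Let $\hat G$ be the dual group over $\overline{\mathbb Q}_\ell$, with Lie algebra $\hat{\mathfrak g}$.

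Let $m$ be the order of a regular elliptic element of $W$. The group scheme $\mu_m$ acts on $G$ by conjugation through $\check\rho$, giving a grading $\mathfrak g=\bigoplus_{i\in\mathbb Z/m}\mathfrak g_i$. Put $L=(G^{\mu_m})^\circ$ and $V=\mathfrak g_1$. A functional $\phi\in V^*$ is *stable* if its geometric $L$-orbit is closed and its stabilizer is finite.

Over a local field with residue field $k$ of characteristic $p\ne\ell$, the groups $L(k)$ and $V(k)$ are the Moy–Prasad quotients $P/P^+$ and $P^+/P^{++}$ at the point $\check\rho/m$. Up to conjugacy, these are the only points that admit stable functionals [RY, FR].

Fix a nontrivial additive character $\chi$ of $k$. For stable $\phi\in V^*(k)$, the compact induction of $\chi\circ\phi$ from $P^+$ is a finite sum of supercuspidal representations, called epipelagic [RY]. Guided by the formal degree conjecture, Reeder and Yu [RY, §7.1] predicted that their parameters satisfy
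$$\hat{\mathfrak g}^{I}=0,\qquad \operatorname{Sw}(\hat{\mathfrak g})=|\Phi|/m, \tag{RY}$$
where $I$ is the inertia group. The prediction is of most interest for small $p$, where these representations can lie outside Yu's construction.

Over $K=k((1/t))$, let $\pi(\phi)$ be the summand induced from the extension of $\chi\circ\phi$ that is trivial on the stabilizer of $\phi$ in $L(k)$. Yun [Y] globalized $\pi(\phi)$ and constructed the corresponding $\hat G$-local system $\mathrm{Kl}(\phi)$ on $\mathbb G_{m,k}$. Write $\mathrm{Kl}^{\mathrm{Ad}}$ for its adjoint local system.

**Previous results.**

- For large $p$, parameters satisfying (RY) were constructed by Reeder–Yu [RY] and Kaletha [Kal].
- For $m=h$, (RY) and rigidity of $\mathrm{Kl}(\phi)$ are due to Heinloth–Ngô–Yun [HNY] and Xu–Zhu [XZ].
- Xu and Yi [XY] proved both when $p\nmid m$ and the gradings of $\mathfrak g$ and $\hat{\mathfrak g}$ have Kac coordinate $s_0=1$.
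- Tam [T] proved the conductor formula for $p$-adic classical groups with $p$ odd.

Our main theorem has no hypothesis on the type, on $m$, or on $p$.

**Theorem A.** *Let $k$ be any finite field and let $\phi\in V^*(k)$ be stable.*

1. *The monodromy of $\mathrm{Kl}(\phi)$ at $\infty$ satisfies (RY). So does the Genestier–Lafforgue parameter of $\pi(\phi)$.*
2. *$\mathrm{Kl}(\phi)$ is cohomologically rigid: $H^*(\mathbb P^1_{\bar k},j_*\mathrm{Kl}^{\mathrm{Ad}})=0$, where $j:\mathbb G_m\hookrightarrow\mathbb P^1$.*
3. *All slopes of $\mathrm{Kl}^{\mathrm{Ad}}$ at $\infty$ are less than $1$.*

For any local field $F$ with residue field $k$ and a chosen uniformizer, Deligne [D] gives an isomorphism $W_F/I_F^1\cong W_K/I_K^1$ preserving the upper numbering. Parts (1) and (3) therefore imply:

**Corollary B.** *For every such $F$ and every stable $\phi\in V^*(k)$, the monodromy of $\mathrm{Kl}(\phi)$ at $\infty$ transfers to a Langlands parameter $W_F\to\hat G$ satisfying (RY).*

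We do not compare this parameter with that of Fargues–Scholze when $F$ has characteristic zero. Nor do we treat the summands other than $\pi(\phi)$.

Romano proved the next theorem for $G_2$ [Ro2] and for $F_4$ with $m\neq2$ [Ro1]. Part (2) is her conjecture [Ro1], for all $m$ that admit stable vectors.

**Theorem C.**

1. *There is an $L$-invariant polynomial $\Delta\in\mathbb Z[V^*]$ such that, over every field, $\phi$ is stable if and only if $\Delta(\phi)\ne0$.*
2. *Suppose $m\mid h$, and let $\phi\in\mathfrak g^*$ be stable for the grading of order $h$, in characteristic $p$. Then $\phi$ is stable for the grading of order $m$ if and only if $p\nmid h/m$.*

**Method.** We show that the Betti numbers of $\mathrm{Kl}^{\mathrm{Ad}}$ do not depend on $p$ or $\phi$. Its cohomology is that of an exponential sum on an affine cone over $\mathbb Z$ with a homogeneous phase (§3). Stability forces the zero locus of the phase to be transverse to the relevant strata in every characteristic (§4). The family is therefore locally acyclic (§5), and it suffices to compute for large $p$ (§6).

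## 2. Stable functionals over $\mathbb Z$

Fix $T\subset B$, with nilradical $\mathfrak n$, and a Chevalley basis $e_\beta,h_\beta$. We view $V^*$ inside $\mathfrak g^*$.

For $0\ne\lambda\in X_*(T)$, let $E_\lambda\subset V^*$ be the annihilator of the positive $\lambda$-weight spaces of $V$. By the Hilbert–Mumford criterion, the non-stable locus is the union of the finitely many sets $L\cdot E_\lambda$.

Suppose $E\subset V^*$ is a sum of weight spaces that is stable under a Borel subgroup of $L$. Then $L\cdot E$ is the image of a proper map from a vector bundle over the flag scheme of $L$. Hence
$$L\cdot E\text{ is closed in }V^*_{\mathbb Z}\text{ and is the closure of its generic fibre.}\tag{2.1}$$

*Proof of Theorem C(1).* In characteristic zero, $\phi\in V^*$ is stable exactly when it is regular semisimple [RLYG, Lemma 13]. The ellipticity condition in that lemma is automatic here, since regular elements of order $m$ are conjugate [Sp].

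Let $\Delta$ be the restriction to $V^*$ of the discriminant of $\mathfrak g^*_{\mathbb Q}$, scaled to be primitive and integral. Both $\{\Delta=0\}$ and, by (2.1), the non-stable locus are the closures of their generic fibres. So they coincide. ∎

Call a Borel subgroup *adapted* to a functional if the functional kills its nilradical. Over an algebraically closed field, every functional on the Lie algebra of a reductive group has an adapted Borel subgroup. As this subgroup varies, the induced functional on the abstract Cartan algebra runs through a whole Weyl group orbit. Both facts are standard in characteristic zero. They follow in general by lifting the functional and using properness of the flag scheme.

**Lemma 1.** *Let $\phi$ be stable over an algebraically closed field. It has finitely many adapted Borel subgroups $B'$. Each pair $(B',\phi)$ is $G$-conjugate to a pair $(B,\psi_0)$ such that*
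$$\psi_0(e_\beta)\neq0\iff-\beta\text{ is a simple root}.\tag{2.2}$$

*Proof.* Let $E\subset V^*$ be the annihilator of the root spaces of height $>1$. In characteristic zero, identify $V^*$ with $\mathfrak g_{-1}$. Then $E$ contains the principal nilpotent $e_-=\sum_{\alpha\text{ simple}}e_{-\alpha}$, and $[\mathfrak g_0,e_-]+E=\mathfrak g_{-1}$ by $\mathfrak{sl}_2$-theory. So $L\cdot E$ is dense, and (2.1) gives $L\cdot E=V^*$ in every characteristic.

We may thus assume $\phi\in E$. If $\phi$ killed a simple root vector, it would lie in $E_\lambda$ for a multiple $\lambda$ of the corresponding fundamental coweight. So $\phi|_{\mathfrak n}$ is nonzero exactly on the simple root spaces. In particular it is invariant under the unipotent radical $U$ of $B$.

If $uw\cdot B$ is adapted, with $u\in U$ and $w\in W$, then $w\mathfrak n$ contains no simple root space, so $w=w_0$. The adapted Borel subgroups therefore form a complete subvariety of the big cell, which must be finite. Take $\psi_0=(uw_0)^{-1}\phi$. ∎

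## 3. The Kloosterman cone

### The spaces

For $x\in\mathbb A^1$, consider $G$-bundles on $\mathbb P^1_z$ trivialized away from the divisor $z^m=x$. They form a Beilinson–Drinfeld Grassmannian, ind-projective over $\mathbb A^1_{\mathbb Z}$. The open locus where the bundle is trivial is the group of maps $g:\mathbb P^1\smallsetminus\{z^m=x\}\to G$ with $g(\infty)=1$.

Let $\mu_m$ act by $g(z)\mapsto\check\rho(\zeta)g(\zeta z)\check\rho(\zeta)^{-1}$. Let $\mathcal U\subset\mathbf{Gr}$ be the scheme-theoretic fixed loci of the open locus and of the Grassmannian. For $g\in\mathcal U_x$ write $g=1+g_1/z+\cdots$ at $\infty$. Then $g_1\in V$, and we set
$$f(x,g)=\phi(g_1).$$
This is a homomorphism on each group $\mathcal U_x$.

*Scaling* is the action $g(z)\mapsto g(z/c)$. It multiplies $x$ by $c^m$ and $f$ by $c$. If $g$ has pole order at most $n$ in a faithful representation, then $(z^m-x)^ng$ is a monic matrix polynomial whose lower coefficients have positive weight. So the bounded pieces of $\mathcal U$ are affine, and scaling contracts them to the vertex $(0,1)$. All our sheaves are supported on bounded pieces.

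Put $t=z^m$ and $\tilde g(t)=\check\rho(z)g(z)\check\rho(z)^{-1}$. Over $x\neq0$ we descend along the $\mu_m$-torsor $z\mapsto t$ and use the coordinate $t=x(1+s)$. This gives
$$\mathbf{Gr}|_{\mathbb G_m}=\mathbb G_m\times\mathrm{Gr},\qquad \mathrm{Gr}=G((s))/G[[s]].$$
Put $X=\mathcal U|_{\mathbb G_m}$ and $X_\nu=X\cap(\mathbb G_m\times\mathrm{Gr}_\nu)$, where $\mathrm{Gr}_\nu$ is the $G[[s]]$-orbit of $s^\nu$.

Define $\phi(t)=z\,\check\rho(z)\phi\in\mathfrak g^*[t^{\pm1}]$. For $\xi\in\operatorname{Lie}\mathcal U_x$ with $x\neq0$, the function $\langle\phi(t),\tilde\xi\rangle=z\langle\phi,\xi\rangle$ vanishes at $0$ and equals $df(\xi)$ at $\infty$. The residue theorem on the $t$-line gives
$$df(\xi)=\operatorname{Res}_{t=x}\langle\phi(t),\tilde\xi\rangle\,dt/t.\tag{3.1}$$

### Symmetries

We use two kinds of one-parameter groups acting on $\mathbf{Gr}$. Both preserve each $\mathbb G_m\times\mathrm{Gr}_\nu$.

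- *Vertical symmetries* are homomorphisms from $\mathbb G_a$ or $\mathbb G_m$ to $G[z]^{\mu_m}$, acting by left multiplication. Their tangent vectors span $\mathfrak g[z]^{\mu_m}$. Indeed, besides $\mathfrak t$ and the invariant root vectors, one obtains $z^{a+b}h_\beta$ by conjugating $z^be_{-\beta}$ by $u_\beta(z^a)$.
- *Rotation* is the action $g(z)\mapsto\check\rho(c)^{-1}g(z/c)\check\rho(c)$, regarded as an action of $\mathbb G_m/\mu_m$. It preserves $\mathcal U$. On $\mathbb G_m\times\mathrm{Gr}$ it is multiplication on the first factor.

When $p\mid m$, scaling does not move $x$ to first order, but rotation does.

### Yun's results

Let $\mathrm{IC}$ be the perverse sheaf on $\mathrm{Gr}$ attached to $\hat{\mathfrak g}$. It is supported on the $\mathrm{Gr}_\nu$ with $\nu$ zero or a coroot. It is defined over $\mathbb Z[1/\ell]$, compatibly with base change, and its cohomology sheaves on each $\mathrm{Gr}_\nu$ come from lisse sheaves on the base [RS].

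Write $\mathcal L(\cdot)$ for the Artin–Schreier sheaf of $\chi$. For $k$ finite and $\phi$ stable, we use the following from [Y, §§2–5].

- **(Y1)** $\mathrm{Kl}^{\mathrm{Ad}}=Rx_!(\mathrm{IC}\otimes\mathcal L(f))$, where $x:X\to\mathbb G_m$.
- **(Y2)** The Frobenius classes of $\mathrm{Kl}(\phi)$ are the Satake parameters of a cuspidal automorphic representation $\Pi$ over $k(t)$ with $\Pi_\infty=\pi(\phi)$.
- **(Y3)** $\mathrm{Kl}(\phi)$ is tame at $0$. Its monodromy there is the unipotent class attached to the two-sided cell of the longest element of the Weyl group of $L$. In particular $\dim\hat{\mathfrak g}^{I_0}=\dim L=|\Phi|/m$.

The summand in (Y2) is $\pi(\phi)$ because Yun's eigenfunction is invariant under the stabilizer of $\phi$ in $L(k)$.

## 4. Transversality

In this section $k$ is any algebraically closed field and $\phi$ is stable. Put $\Sigma_x=\{g\in\mathcal U_x(k):g\phi=\phi\}$. Part (b) of the next lemma is a Higgs bundle version of Yun's cleanness argument.

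**Lemma 2.**

(a) *All vertical derivatives of $f$ vanish at $(x,g)$ if and only if $g\in\Sigma_x$.*

(b) *$\Sigma_x$ is the set of all points of $\mathbf{Gr}_x$ for which $\phi$ extends to a regular section of the coadjoint bundle. It is finite in each bounded piece, and $\Sigma_0=\{1\}$.*

*Proof.* (a) For $\xi\in\mathfrak g[z]^{\mu_m}$, split $g^{-1}\xi$ into a polynomial and a part vanishing at $\infty$. Only the second part moves the point. So the derivative of $f$ along $\xi$ is the coefficient of $1/z$ in $\langle g\phi,\xi\rangle$. This coefficient vanishes automatically for $\xi\in\mathfrak g[z]$ of nontrivial $\mu_m$-weight. Its vanishing for all $\xi\in\mathfrak g[z]$ means that $g\phi$ is constant, hence equal to $\phi$.

(b) Suppose $\phi$ extends regularly and the bundle $\mathcal E$ is nontrivial. Then $\mathcal E$ has a canonical Harder–Narasimhan reduction to a proper parabolic subgroup $Q$. Since $H^0(\mathcal E(\mathfrak g/\mathfrak q))=0$, this is an isolated reduced point of the scheme of reductions. So it is fixed by the group scheme $\mu_m$.

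The nilradical bundle is a sum of positive line bundles, so $\phi$ kills it. At $z=\infty$ we obtain a $\mu_m$-fixed proper parabolic subgroup of $G$ whose nilradical is killed by $\phi$.

Since $\mu_m$ is linearly reductive, a tangent space calculation shows that every $L$-orbit in $(G/Q)^{\mu_m}$ is open. Each orbit is therefore closed and contains a $T$-fixed point. Thus an $L$-conjugate of $\phi$ lies in some $E_\lambda$, a contradiction.

So the point is some $g\in\mathcal U_x$. Regularity of $g^{-1}\phi$ on $\mathbb P^1$ then means that $g^{-1}\phi=\phi$. Regularity is a closed condition on $\mathbf{Gr}_x$, so the bounded pieces of $\Sigma_x$ are both projective and affine, hence finite. Finally, $\Sigma_0$ is stable under scaling, so it is the vertex. ∎

Let $\alpha$ be a dominant root and $\nu=\alpha^\vee$. Write $\mathfrak g=\bigoplus_{|j|\le3}\mathfrak g(j)$ for the $\nu$-grading, and $Q$ for the parabolic subgroup with Lie algebra $\mathfrak g(\ge0)$. The root groups in $\mathfrak g(\ge2)$ commute, as do those in $\mathfrak g(\le-2)$. We write $\exp$ for their product.

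Call $\psi=\psi_0+s\psi_1+\cdots\in\mathfrak g^*[[s]]$ *degenerate* if, for some dominant root $\alpha$,
$$\psi(\mathfrak g(j))\subset s^jk[[s]]\ \text{ for all }j,\qquad\text{and}\qquad\psi_0(h_\alpha)=0.$$
Let $\mathrm{Fl}_\psi$ be the set of Iwahori subgroups $J$ such that $\langle\psi,\xi\rangle$ has zero constant term for all $\xi\in\operatorname{Lie}J^+$, where $J^+$ is the pro-unipotent radical. It is closed in the affine flag variety.

**Lemma 3.** *For $x\ne0$, the set $\mathrm{Fl}_{\phi(x(1+s))}$ contains no curve. If $\psi$ is degenerate, then $\mathrm{Fl}_\psi$ contains a curve. Hence no $G[[s]]$-conjugate of $\phi(x(1+s))$ is degenerate.*

*Proof.* By Lemma 2(b), the first set projects into $\Sigma_x\subset\mathrm{Gr}$. Each fibre is the set of Borel subgroups adapted to $\phi(x)$. As $\phi(x)$ is conjugate to a nonzero multiple of $\phi$, the fibres are finite by Lemma 1.

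Now let $\psi$ be degenerate. Conjugating by the centralizer of $\nu$, we may assume $\psi_0(\mathfrak n)=0$. The pairing $\psi_0([\cdot,\cdot])$ on $\mathfrak g(2)\times\mathfrak g(-2)$ is then triangular with respect to height. One diagonal entry is $\psi_0(h_\alpha)=0$, so we can choose $0\neq e\in\mathfrak g(2)$ in its kernel.

Give $s^n\mathfrak g(j)$ the degree $2n+j$. Let $J$ be the Iwahori subgroup with
$$\operatorname{Lie}J^+=(\text{positive degree})+(\mathfrak n\cap\mathfrak g(0))+s\,\mathfrak g(-2).$$
By degeneracy, the constant term of $\psi$ vanishes in positive degree and on $s^{-1}\mathfrak g(2)$.

The element $\exp(ce/s)$ preserves degrees. Modulo $s^{-1}\mathfrak g(2)$, it fixes $\mathfrak g(0)$ and sends $s\xi\in s\mathfrak g(-2)$ to $s\xi+c[e,\xi]$. So the distinct points $\exp(ce/s)\cdot J$, for $c\in k$, all lie in $\mathrm{Fl}_\psi$. ∎

We need one local computation. Suppose $g=as^{-\nu}a'$, with $a,a'\in G[[s]]$, fixes $\psi\in\mathfrak g^*[[s]]$. Put $\psi'=a^{-1}\psi$. Then
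$$\psi'(\mathfrak g(j))\subset s^jk[[s]],\qquad \operatorname{Res}\langle\psi,g^{-1}dg\rangle=-\psi'_0(h_\alpha).\tag{4.1}$$
The inclusion holds because $s^\nu\psi'=a'\psi$ is integral. For the residue, note that $\langle\psi,g^{-1}dg\rangle=\langle\psi,dg\,g^{-1}\rangle$, and pair $\psi$ with
$$dg\,g^{-1}=da\,a^{-1}-\operatorname{Ad}(a)h_\alpha\,ds/s+\operatorname{Ad}(g)(a'^{-1}da').$$

Let $\Omega=\{w\in G[s^{-1}]:w=1+w_1/s+\cdots\}$ be the big cell of $\mathrm{Gr}$. It is contracted to $1$ by $(r_\epsilon w)(s)=w(s/\epsilon)$. By (3.1),
$$f(x,r_\epsilon w)=\epsilon F_0(x,w)+O(\epsilon^2),\qquad F_0(x,w)=\langle\phi(x),w_1\rangle.\tag{4.2}$$

**Proposition 4.** *Let $\nu$ be a dominant coroot.*

(a) *At every point of $X_\nu$, and at every point of $\mathcal U_0$ other than the vertex, $f$ has nonzero derivative along a vertical symmetry or along rotation.*

(b) *At every point of $\mathbb G_m\times(\Omega\cap\mathrm{Gr}_\nu)$, $F_0$ has nonzero derivative along a one-parameter subgroup of $G[s]$ or along rotation.*

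*Proof of (a).* By Lemma 2 we may assume that $x\ne0$ and $g\in\Sigma_x$. By (3.1), the derivative along rotation is $-\operatorname{Res}_{t=x}\langle\phi(t),\tilde g^{-1}d\tilde g\rangle$. Since $-\nu\in W\nu$, formula (4.1) applies. If the derivative vanished, a conjugate of $\phi(x(1+s))$ would be degenerate, contradicting Lemma 3.

*Proof of (b).* Put $\psi=\phi(x(1+s))$ and suppose all these derivatives vanish at $(x,w)$. The computation in Lemma 2(a), with $m=1$, gives $w\psi_0=\psi_0$. Rotation gives $\psi_1(w_1)=0$. We will conjugate $\psi$ to a degenerate series.

*Step 1: normal form.* Conjugating $\psi$ and $w$ by $G(k)$, we may write the point $w\in\mathrm{Gr}_\nu$ as
$$w=\exp(se'+s^2e'')\,s^{-\nu},\qquad e'\in\mathfrak g(\le-2),\quad e''\in\mathfrak g(-3).$$
The form $w^{-1}dw$ has no residue. So (4.1), applied to the constant series $\psi_0$, gives
$$\psi_0(\mathfrak g(\geq1))=0,\qquad\psi_0([e',\mathfrak g(\ge2)])=0,\qquad\psi_0(h_\alpha)=0.$$
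In particular $Q$ contains a Borel subgroup adapted to $\psi_0$. By Lemma 1, after a further conjugation by $Q(k)$, we may assume (2.2).

*Step 2: a pairing of corank at most one.* The roots of $\mathfrak g(\ge2)$ form a chain $\beta_1,\dots,\beta_r$ whose successive differences are simple roots. If $\alpha$ is long, the chain is just $\alpha$. If $\alpha$ is short, it is:

- in types $B_n$ and $F_4$ (with $n=4$): $\varepsilon_1-\varepsilon_2,\dots,\varepsilon_1-\varepsilon_n,\ \varepsilon_1,\ \varepsilon_1+\varepsilon_n,\dots,\varepsilon_1+\varepsilon_2$;
- in type $C_n$: $2\varepsilon_2,\ \varepsilon_1+\varepsilon_2,\ 2\varepsilon_1$;
- in type $G_2$: the roots of heights $3,4,5$, with $\beta_1=\alpha$.

Since $\beta_i+\beta_{i+1}$ is not a root, $[e_{\beta_i},e_{-\beta_{i+1}}]=\pm e_{\beta_i-\beta_{i+1}}$. By (2.2), the pairing $\omega=\psi_0([\cdot,\cdot])$ on $\mathfrak g(\ge2)\times\mathfrak g(\le-2)$ is bidiagonal with nonzero superdiagonal entries. Its left and right kernels therefore have dimension at most one.

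*Step 3: $w=\exp(e/s)$ for some $e\in\mathfrak g(\ge2)\smallsetminus\mathfrak g(3)$.*

First suppose $\mathfrak g(3)=0$. Then $w$ is fixed by $w(s)\mapsto\nu(c)w(c^2s)\nu(c)^{-1}$. So $w(c^2)=\nu(c)^{-1}w(1)\nu(c)$ is a polynomial in $c^{-2}$ with constant term $1$. This forces $w(1)\in\exp\mathfrak g(2)$, and the claim follows since $w\ne1$.

Otherwise $G=G_2$ and $\alpha$ is short. The right kernel of $\omega$ is $ke_{-\alpha}$, so $e'=ce_{-\alpha}$. The claim is invariant under the subgroup $\mathrm{SL}_2$ centralizing the root groups of $\pm\alpha$. To prove it we may therefore take $e''=c'e_\delta$, where $\delta$ is the lowest root.

If $c=0$, then $w$ lies in the orbit of $s^{-\nu}$ under the loop group of the $\mathrm{SL}_2$ attached to $\delta$. This orbit is closed and $r_\epsilon$-stable, and it does not contain $1$. That contradicts $w\in\Omega$.

So $c\ne0$, and $u_{-\alpha}(cs)s^{-\nu}=u_\alpha(1/cs)$ in $\mathrm{Gr}$. Chevalley's commutator formula gives
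$$u_\delta(c's^2)\,u_\alpha(1/cs)=u_\alpha(1/cs)\prod u_{i\delta+j\alpha}(c_{ij}s^{2i-j}),$$
with $(i,j)=(1,3),(1,2),(1,1),(1,0),(2,3)$ in this order. Only the first factor of the product can lie outside $G[[s]]$, and its root belongs to $\mathfrak g(3)$. This proves the claim.

*Step 4: conclusion.* Since $w\psi_0=\psi_0$, the vector $e=w_1$ spans the left kernel of $\omega$. Since $\psi_1(e)=0$, the restriction of $\psi_1$ to $\mathfrak g(\ge2)$ equals $-\omega(\cdot,\xi)$ for some $\xi$. Conjugating $\psi$ by $\exp(s\xi)$ makes this restriction zero.

Since $e\notin\mathfrak g(3)$, every functional on $\mathfrak g(3)$ has the form $\omega(\cdot,\xi')$. Conjugating by a suitable $\exp(s^2\xi')$ therefore makes $\psi_2$ vanish on $\mathfrak g(3)$. Now $\psi$ is degenerate, contradicting Lemma 3. ∎

## 5. Independence of the characteristic

Let $S=\{\Delta\ne0\}\subset V^*_{\mathbb Z[1/\ell]}$. This is a connected scheme. We form $X$ and $f$ over $S$, using the universal stable functional.

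**Proposition 5.** *If $\nu$ is zero or a coroot, the compactly supported cohomology sheaves of $X_\nu$ and of $X_\nu\cap\{f=0\}$ over $S$ are lisse.*

*Proof.* The case $\nu=0$ is trivial, so let $\nu$ be a coroot. It suffices to use coefficients $\Lambda=\mathbb Z/\ell^n$ and to show that all specialization maps are bijective. So we base change to a complete discrete valuation ring with algebraically closed residue field.

Write $\mathrm{Van}$ for vanishing cycles over this ring. Write $\Lambda_Y$ for the constant sheaf on a locally closed subset $Y$, extended by zero. We use two tools.

**(H) Hyperbolic localization** [Ri, Theorem 3.3]. Let $\mathbb G_m$ act étale-locally linearizably on a scheme of finite type. Let $\mathrm{Loc}$ be $*$-restriction to the attractor followed by $!$-pushforward to the fixed locus. On equivariant complexes, $\mathrm{Loc}$ commutes with nearby cycles through the base change maps, and hence with $\mathrm{Van}$. All actions below are Zariski-locally linearizable. Our use of (H) to detect vanishing is modelled on [HR, FS].

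**(T) Transverse sections.** Let $A=\mathbb G_a$ or $\mathbb G_m$ act on $Z$, and let $\mathcal F$ be equivariant with $\mathrm{Van}\,\mathcal F=0$. Let $F$ be a function near a point $y$ of the special fibre, with $F(y)=0$ and with nonzero derivative along $A$ at $y$. Then $\mathrm{Van}(\mathcal F|_{F=0})_y=0$. Indeed, the action map $A\times\{F=0\}\to Z$ is étale at $(1,y)$, and it pulls $\mathcal F$ back to $\Lambda\boxtimes\mathcal F|_{F=0}$.

*Step 1: the sheaf $\mathcal F=\Lambda_{\mathbb G_m\times\mathrm{Gr}_\nu}$ on $\mathbf{Gr}$ has no vanishing cycles.*

Act on $\mathrm{Gr}$ by $g(s)\mapsto\lambda(c)g(c^Ns)\lambda(c)^{-1}$, with $\lambda$ regular dominant and $N\gg0$. The attracting cells are the Iwahori orbits, so $\mathrm{Loc}\,\Lambda_{\mathrm{Gr}_\nu}$ is constant. By (H), $\mathrm{Van}\,\Lambda_{\mathrm{Gr}_\nu}$ has zero compactly supported cohomology on each cell. It is constant on each cell by equivariance, and the cells are affine spaces. So it is zero. This handles $x\neq0$.

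Now use the same action on $\mathbf{Gr}$, in the variable $z$. The attractor lies in $x=0$, so $\mathrm{Loc}\,\mathcal F=0$. The cells are the $\mu_m$-fixed loci of Iwahori orbits. Each is a product of root groups acting by vertical symmetries, so $\mathrm{Van}\,\mathcal F$ is constant on it. As before, $\mathrm{Van}\,\mathcal F=0$.

*Step 2: the hypersurface.* Put $\mathcal F'=\Lambda_{X_\nu\cap\{f=0\}}$ on $\mathcal U$. By Proposition 4(a) and (T), $\mathrm{Van}\,\mathcal F'$ is supported on the line $g=1$.

*Step 3: the points $(x,1)$ with $x\ne0$.* Consider the open set
$$Z=\{(\epsilon,x,w)\in\mathbb A^1\times\mathbb G_m\times\Omega:\ (x,r_\epsilon w)\in X\}.$$
It contains $\{\epsilon=0\}$ and $\{w=1\}$. By (4.2), the function $F=f(x,r_\epsilon w)/\epsilon$ is regular on $Z$ and equals $F_0$ at $\epsilon=0$. Let
$$\mathcal G=\Lambda_{\{\epsilon\ne0,\ w\in\mathrm{Gr}_\nu,\ F=0\}}.$$

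Over $\epsilon\ne0$, the sheaf $\mathcal G$ is the smooth pullback of $\mathcal F'$ by $(\epsilon,x,w)\mapsto(x,r_\epsilon w)$, so Step 2 applies. Along $\epsilon=0$, apply Proposition 4(b) and (T) to $\Lambda_{\{\epsilon\neq0,\,w\in\mathrm{Gr}_\nu\}}$, which has no vanishing cycles by Step 1. Together these show that $\mathrm{Van}\,\mathcal G$ is supported on $w=1$.

The sheaf $\mathcal G$ is equivariant for $(\epsilon,x,w)\mapsto(\epsilon/c,x,r_cw)$. The attractor is $\{\epsilon=0\}$, and the attractor of the inverse action is $\{w=1\}$. The sheaf $\mathcal G$ vanishes on both.

Applying (H) to the action gives $(\mathrm{Van}\,\mathcal G)_{(0,x,1)}=0$. Applying it to the inverse action then gives
$$0=R\Gamma_c(\mathbb A^1\times\{(x,1)\},\mathrm{Van}\,\mathcal G)=R\Gamma_c(\mathbb G_m,\Lambda)\otimes(\mathrm{Van}\,\mathcal F')_{(x,1)}.$$
So $(\mathrm{Van}\,\mathcal F')_{(x,1)}=0$.

*Step 4: the vertex.* For inverse scaling on $\mathcal U$, the attractor is the vertex, where $\mathcal F'$ vanishes. By (H), $\mathrm{Van}\,\mathcal F'$ vanishes there too. Hence $\mathrm{Van}\,\mathcal F'=0$.

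For scaling itself, the attractor is all of $\mathcal U$, and $\mathrm{Loc}$ is $!$-pushforward to the base. By (H), the pushforwards of $\mathcal F|_{\mathcal U}$ and of $\mathcal F'$ have no vanishing cycles. This says that their specialization maps are bijective. ∎

**Corollary 6.** *The numbers $b_i=\dim H^i_c(\mathbb G_{m,\bar k},\mathrm{Kl}^{\mathrm{Ad}})$ are the same for all finite fields $k$ of characteristic $\ne\ell$ and all stable $\phi$.*

*Proof.* Let $\mathcal K=Rf_!\mathrm{IC}$ on $\mathbb A^1_S$, and let $q:\mathbb A^1_S\to S$ be the projection. Write $\mathcal K_0,\mathcal K_1$ for the restrictions of $\mathcal K$ to the sections $0$ and $1$. By scaling, $\mathcal K=q^*\mathcal K_1$ on $\mathbb G_{m,S}$.

By Proposition 5, $\mathcal K_0$ and $Rq_!\mathcal K$ are lisse. Hence so is $\mathcal K_1\otimes R\Gamma_c(\mathbb G_m)$, and so is its direct summand $\mathcal K_1[-1]$.

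Homotopy invariance gives $Rq_*\mathcal K=\mathcal K_0$, and thus a map $q^*\mathcal K_0\to\mathcal K$. Its cone $\mathcal N$ vanishes along $0$. On $\mathbb G_{m,S}$, the cohomology sheaves of $\mathcal N$ are lisse, and they are unipotent on each geometric fibre.

Now restrict to the fibre at $\phi$. Since $R\Gamma_c(\mathbb A^1,\mathcal L)=0$, (Y1) gives
$$R\Gamma_c(\mathbb G_m,\mathrm{Kl}^{\mathrm{Ad}})=R\Gamma_c(\mathbb A^1,\mathcal K\otimes\mathcal L)=R\Gamma_c(\mathbb G_m,\mathcal N\otimes\mathcal L).$$
As $R\Gamma_c(\mathbb G_m,\mathcal L)=\overline{\mathbb Q}_\ell[-1]$, we get $b_{i+1}=\operatorname{rank}\mathcal H^i(\mathcal N)$. This rank is constant because $S$ is connected. ∎

## 6. Proof of Theorem A

### The Betti numbers

**Proposition 7.** *We have $b_0=b_2=0$ and $b_1=|\Phi|/m$.*

*Proof.* Fix $\phi\in V^*(\mathbb Z)$ with $\Delta(\phi)\ne0$. By Corollary 6 it suffices to treat its reduction modulo one large prime $p$. Let $\mathcal K'=Rf_!(\mathrm{IC}|_{\mathcal U_1})$, a complex on $\mathbb A^1$.

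First work over $\mathbb C$. By Lemma 2, the stratified critical points of $f$ on $\mathcal U_1$ are the points of $\Sigma_1$, and they are isolated. They include the $|\Phi|$ points $(z-1)^\nu$, where $\nu$ runs over the coroots of the maximal torus centralizing $\phi$.

At these points, $f$ equals its derivative along scaling, which is $m$ times its derivative along rotation. So $f\ne0$ there, by Proposition 4(a).

The conormal bundle of every stratum in the support of $\mathrm{IC}$ occurs in its characteristic cycle [EM]. Hence the vanishing cycles of $\mathrm{IC}$ for $f$ are nonzero at each of these isolated critical points. After compactifying $f$, each such point is still an isolated point of the support of the vanishing cycles. It therefore contributes a direct summand to the vanishing cycles of $\mathcal K'$. So the vanishing cycles of $\mathcal K'$ at nonzero points of $\mathbb A^1$ have total dimension at least $|\Phi|$.

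By spreading out, the same holds modulo every large $p$, and $\mathcal K'$ is then tamely ramified everywhere. By scaling, the pullback of $\mathrm{Kl}^{\mathrm{Ad}}$ along $t=z^m$ is the Fourier transform of $\mathcal K'$. Laumon's stationary phase formula [La] now shows that wild inertia at $\infty$ acts on $\hat{\mathfrak g}$ through characters $\mathcal L(cz)$, and that at least $|\Phi|$ of them are nontrivial.

The image of wild inertia is thus an abelian $p$-group. As $p$ is large, it lies in a maximal torus $\hat T$. Every root $\beta$ of $\hat T$ must then restrict to a character $\mathcal L(c(\beta)z)$ with $c(\beta)\ne0$. Therefore $\operatorname{Sw}_\infty=|\Phi|/m$, and the wild inertia invariants are exactly $\hat{\mathfrak t}$.

Inertia normalizes $\hat T$, and a tame generator acts by some $w\in W$. The additive function $c$ is a regular eigenvector of $w$ whose eigenvalue has order $m$. Since $p\nmid|W|$, it lifts to a regular eigenvector in characteristic zero. So $w$ is regular of order $m$, hence elliptic [Sp].

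Thus $\hat{\mathfrak g}^{I_\infty}=\hat{\mathfrak t}^w=0$, and $b_2=0$ by duality. Also $b_0=0$. Finally, tameness at $0$ and the Grothendieck–Ogg–Shafarevich formula give $b_1=|\Phi|/m$. ∎

### Parts (1) and (2)

Now let $p$ and $\phi$ be arbitrary. By Proposition 7, (Y3) and the Grothendieck–Ogg–Shafarevich formula,
$$\operatorname{Sw}_\infty(\hat{\mathfrak g})=b_1=|\Phi|/m.$$
Since $b_2=0$, duality gives $H^0(\mathbb G_m,\mathrm{Kl}^{\mathrm{Ad}})=0$. As in [HNY, Y], we then have an exact sequence
$$0\to\hat{\mathfrak g}^{I_0}\oplus\hat{\mathfrak g}^{I_\infty}\to H^1_c(\mathbb G_m,\mathrm{Kl}^{\mathrm{Ad}})\to H^1(\mathbb P^1,j_*\mathrm{Kl}^{\mathrm{Ad}})\to0 .$$
By (Y3), $\dim\hat{\mathfrak g}^{I_0}=|\Phi|/m=b_1$. So $\hat{\mathfrak g}^{I_\infty}=0$, and $j_*\mathrm{Kl}^{\mathrm{Ad}}$ has no cohomology.

Let $M$ be the representation of $W_K$ on $\hat{\mathfrak g}$ given by $\mathrm{Kl}^{\mathrm{Ad}}$. Let $\sigma$ be the Genestier–Lafforgue parameter of $\pi(\phi)$. By local-global compatibility [GL], $\sigma$ is the semisimplified restriction of a global parameter of $\Pi$. So (Y2) and Chebotarev's theorem give
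$$\operatorname{Ad}\circ\sigma\cong M^{\mathrm{ss}}.\tag{6.1}$$
The logarithm of the unipotent monodromy of $M$ lies in $\hat{\mathfrak g}^{I_\infty}=0$. Hence inertia has finite image, and $M$ and $M^{\mathrm{ss}}$ agree on inertia. So $\sigma$ satisfies (RY).

### Part (3)

Let $k'/k$ be a finite extension and let $b\in k'$. The translation $\tau_b:t\mapsto t+b$ acts trivially on $P/P^{++}$, because $m>1$. So over $k'(t)$, the cuspidal representations $\Pi$ and $\tau_b^*\Pi$ have the same component at $\infty$. The argument for (6.1) applies to both, and gives
$$(\tau_b^*M)^{\mathrm{ss}}\cong M^{\mathrm{ss}}$$
as representations of the Weil group of $k'((1/t))$.

Let $N_c=\mathcal F^{(\infty,c)}(M)$ be Laumon's local Fourier transforms [La], with dual coordinate $t'$. These functors are exact and turn translation into twisting. So $N_c^{\mathrm{ss}}$ is invariant under twisting by every $\mathcal L(bt')$.

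For $c=\infty$, these are infinitely many distinct characters of inertia as $k'$ grows. Hence $N_\infty=0$, which means that all slopes of $M$ are at most $1$.

For finite $c\neq0$, choose $k'\ni c$ so large that no two Frobenius eigenvalues on $N_c$ differ by a nontrivial root of unity. Twisting multiplies these eigenvalues by $\chi(\operatorname{Tr}_{k'/k}bc)$, which is nontrivial for some $b$. Hence $N_c=0$, which means that $M\otimes\mathcal L(ct)$ has no slope less than $1$.

An irreducible representation of inertia of slope $1$ acquires slope less than $1$ after some such twist [Ka, 8.5.7]. So slope $1$ does not occur in $M$. ∎

## 7. Romano's conjecture

We first complete Lemma 3 to a criterion for stability.

**Proposition 8.** *Over an algebraically closed field, $\phi\in V^*$ is stable if and only if $\mathrm{Fl}_{\phi(1+s)}$ contains no curve.*

*Proof.* One direction is Lemma 3. Conversely, suppose $\phi$ is not stable. It lies in some $L\cdot E_\lambda$, so it lifts to a non-stable functional $\phi'$ in characteristic zero.

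Then $\phi'$ is not regular semisimple. So a conjugate of $\phi'$ kills both $\mathfrak n$ and $h_\alpha$ for some dominant root $\alpha$. In characteristic zero, $\phi'(1+s)$ is $G[[s]]$-conjugate to $(1+s)^{1/m}\phi'$, hence to a degenerate series. By Lemma 3, $\mathrm{Fl}_{\phi'(1+s)}$ contains a curve. Since the affine flag scheme is ind-projective, this curve specializes to a curve in $\mathrm{Fl}_{\phi(1+s)}$. ∎

*Proof of Theorem C(2).* Put $d=h/m$. The Laurent polynomials attached to $\phi$ for the two gradings satisfy $\phi_m(t)=\phi_h(t^d)$.

If $p\nmid d$, then $s\mapsto(1+s)^d-1$ is an automorphism of $k[[s]]$. So $\phi$ is stable for $m$, by Proposition 8.

Suppose $p\mid d$. Then $\phi_m(1+s)\equiv\phi\pmod{s^2}$. Let $B'$ be adapted to $\phi$, and let $\bar\phi$ be the induced functional on $\mathfrak b'/\mathfrak n'$.

We claim that $\bar\phi$ kills some $h_\beta$. Otherwise the triangular pairing $\phi([\cdot,\cdot])$ on $\mathfrak n'\times\mathfrak g/\mathfrak b'$ is perfect. So $B'$ is an isolated reduced point of the scheme of adapted Borel subgroups, and it is fixed by $\mu_p\subset\mu_h$. Then $\mu_p$ acts trivially on $\mathfrak b'/\mathfrak n'$, but it scales $\bar\phi$ by a nontrivial character. Hence $\bar\phi=0$, a contradiction.

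Changing $B'$, we may take $\beta$ dominant (§2). If $G\ne G_2$, then $\mathfrak g(3)=0$, so a conjugate of $\phi_m(1+s)$ is degenerate. By Lemma 3, $\phi$ is not stable for $m$. The case $G_2$ is [Ro2, §4.4]. ∎

**Remark.** Romano [Ro1] also asks whether stable functionals exist over $k$ whenever they exist over $\bar k$. This fails for $D_4$ with $m=4$ and $k=\mathbb F_2$.

Here $V$ is the sum of four standard representations of the $\mathrm{SL}_2$ at the central node $\alpha_2$, with weights $\alpha_i,\alpha_i+\alpha_2$ for $i=0,1,3,4$. Since $|\mathbb P^1(\mathbb F_2)|=3$, two of the four components of any $\phi$ have a common zero, say those with $i=0,1$. Then $\phi\in L\cdot E_\lambda$, where $\lambda$ is a positive multiple of the coweight taking values $(0,0,1,-1,-1)$ on $\alpha_0,\dots,\alpha_4$.
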